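# Reflection Symmetry and the Geometric Duals of von Neumann Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spectral presheaf of a von Neumann algebra is the diagram formed by the state spaces of its commutative subalgebras. To regard it as a noncommutative Gel'fand spectrum, one must say which diagrams occur. Equivalently, one must recognise projection lattices among orthomodular lattices.

We solve this problem for properly infinite algebras of all types, and hence for all von Neumann algebras up to stabilisation. A complete orthomodular lattice is the projection lattice of a properly infinite real AW\*-algebra if and only if it admits reflections in its elements and splits into infinitely many mirror copies of itself. The algebra can be taken complex when the reflections have suitable square roots, and it is then a von Neumann algebra when there are enough probability distributions. No atoms, covering law, modularity or linear structure are assumed.

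The proof has two parts. The first constructs a ring from the reflections, obtaining its addition from the Mermin–Peres square. The second extends Solèr's theorem to all properly infinite Baer \*-rings.

## 1 Introduction

A commutative von Neumann algebra is the algebra of continuous functions on a compact space. The spaces that occur can be described without mentioning algebras: they are the Stonean spaces with enough normal measures [9]. This description makes the passage from observables to states a duality with a concrete geometric category.

For quantum systems, the Kochen–Specker theorem rules out a single space of deterministic states. Hamilton, Isham and Butterfield [15] replace it by the *spectral presheaf*, which has one space for each commutative subalgebra, or *context*. De Silva and Barbosa [8] propose diagrams of this kind as the spaces underlying noncommutative geometry. They observe that a duality requires a characterisation of the diagrams that come from algebras, and they leave this problem open [8, Section 7].

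For von Neumann algebras the problem is an old one. The clopen sets of the diagram form the projection lattice, so we are asking which lattices are the logics of quantum systems, a question going back to Birkhoff–von Neumann [3] and Mackey [23]. The theorems of Piron and Solèr [32, 33] answer it for infinite-dimensional type I factors. Their proofs depend on minimal projections. To our knowledge, no comparable answer was available for type $\mathrm{II}_\infty$, or for the type III algebras of quantum field theory.

We give an answer that covers all three types at once. It rests on a symmetry which is familiar in the complex case as a phase shift by $\pi$: every proposition $p$ has a *reflection*, an involution of the diagram fixing exactly the propositions compatible with $p$.

### Summary of main results

A diagram of Stonean spaces is *complete* if it is the diagram of all contexts of a complete orthomodular lattice, its *logic*. A system of reflections is *stable* if the unit splits into infinitely many mirror images, each carrying a copy of the whole logic. A *quarter-turn* is a square root of a reflection with the same fixed points. Precise definitions are in Sections 2.3 and 3.

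**Theorem 6.4.** *A complete diagram is the spectral presheaf of*

1. *a properly infinite real AW\*-algebra if and only if it admits a stable system of reflections;*
2. *a properly infinite complex AW\*-algebra if and only if it admits a stable system of reflections with quarter-turns;*
3. *a properly infinite von Neumann algebra if and only if it satisfies the condition in (2) and has enough distributions.*

The diagrams in (3) form a category dual to that of properly infinite von Neumann algebras and normal unital Jordan \*-homomorphisms. Their corners are exactly the spectral presheaves of arbitrary von Neumann algebras (Corollary 6.5).

Neither sums nor real numbers occur in conditions (1) and (2). They are produced by two theorems of independent interest.

**Theorem 4.7.** *Let $e_0,e_1,\dots$ be pairwise orthogonal mirror images in a complete orthomodular lattice with reflections. Then $[0,e_0]$ is the projection lattice of a Baer \*-ring.*

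**Theorem 5.4.** *The bounded elements of a properly infinite Baer \*-ring form a real AW\*-algebra with the same projections.*

### Outline

- Section 2 recalls the background and discusses earlier work.
- Section 3 introduces the axioms.
- Section 4 constructs the ring.
- Section 5 constructs the norm and proves completeness.
- Section 6 obtains complex scalars and normal states, and proves the duality.
- Section 7 describes what remains open.

### Notation

In a lattice, $p+q$ is the join of orthogonal elements, and $q-p=q\wedge p^\perp$ for $p\le q$. The interval $[0,e]$ carries the complement $p\mapsto e-p$. Rings are unital, and $\mathcal P(R)$ is the set of projections of a \*-ring $R$.

## 2 Background and motivation

### 2.1 Orthomodular lattices

We refer to [21]. Two elements of a complete orthomodular lattice are *compatible* if they lie in a Boolean subalgebra. Comparable elements are compatible, and so are orthogonal ones. The elements compatible with a given one are closed under complements and arbitrary joins. Every pairwise compatible set lies in a complete Boolean subalgebra.

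The *Sasaki projection* $\phi_f(p)=(p\vee f^\perp)\wedge f$ is the unique element of $[0,f]$ such that
$$r\perp\phi_f(p)\iff r\perp p\qquad\text{for all } r\le f .$$

**Lemma 2.1.** *Let $f,f_1,f_2$ be pairwise orthogonal, $p\le f+f_1$ and $q\le f+f_2$. Then $p\perp q$ if and only if $\phi_f(p)\perp\phi_f(q)$.*

*Proof.* The element $(q\vee f_2)-f_2$ lies below $f$, and $r\le f$ is orthogonal to it exactly when $r\perp q$. Hence $q\vee f_2=\phi_f(q)+f_2$. Since $p\perp f_2$, we have $p\perp q$ if and only if $p\perp\phi_f(q)$, if and only if $\phi_f(p)\perp\phi_f(q)$. ∎

### 2.2 Baer \*-rings

We refer to [2, 22]. A *Baer \*-ring* is a \*-ring in which the right annihilator of every subset is generated by a projection. Every subset $Y$ then has a *range projection* $P$, characterised by $xY=0\iff xP=0$. The projections form a complete orthomodular lattice, in which joins are range projections and compatibility is commutation.

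We write $p\sim q$ if $p=v^*v$ and $q=vv^*$ for some $v$. We call the ring *properly infinite* if $1$ is the join of an infinite sequence of pairwise orthogonal, equivalent projections. For von Neumann algebras and complex AW\*-algebras this is the usual notion [2, §17].

A *real C\*-algebra* is a real Banach \*-algebra satisfying $\|x\|^2\le\|x^*x+y^*y\|$. Equivalently, it is a closed \*-algebra of operators on a real Hilbert space [29]. A real or complex *AW\*-algebra* is a real or complex C\*-algebra which is a Baer \*-ring.

### 2.3 The spectral presheaf

A *diagram* is a contravariant functor $c\mapsto X_c$ from a poset of contexts to Stonean spaces and open continuous maps. A *proposition* is a clopen subset of some $X_c$, identified with its inverse images. The *logic* $L(X)$ is the set of propositions, with complements and inclusions computed within contexts.

We call $X$ *complete* if $L(X)$ is a complete orthomodular lattice and the algebras of clopen sets identify the poset of contexts with the poset of complete Boolean subalgebras of $L(X)$. By Stone duality, a complete diagram and its logic determine each other, and every complete orthomodular lattice occurs. We therefore use the same terminology for both. The *corner* of $X$ at $e$ is the complete diagram with logic $[0,e]$.

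The spectral presheaf of a von Neumann algebra $A$ is the complete diagram with logic $\mathcal P(A)$ [10]. For AW\*-algebras we take this as the definition.

A *map* of complete diagrams $X\to Y$ is a function $L(Y)\to L(X)$ which, on each context $c$ of $Y$, is inverse image along an open continuous map from some $X_{c'}$ to $Y_c$.

### 2.4 Motivation

Much is known about comparing two algebras through their diagrams. In the absence of type $\mathrm I_2$ summands, the diagram determines the Jordan structure. This is due to Döring–Harding [10] for von Neumann algebras and to Hamhalter [14] for AW\*-algebras. Heunen and Reyes [19] recover the associative product by adjoining the group generated by the symmetries. These results start from algebras. The recognition problem was studied by Heunen [17] for classes including the type I algebras, and posed in another form by Flori and Fritz [12].

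On the logical side, the classical method of coordinatisation is projective geometry. It needs either modularity, as in von Neumann's treatment of finite factors by transition probabilities [34], or atoms and the covering law, as in [32, 33, 20]. Foulis [13] coordinatises every orthomodular lattice, but only by a semigroup. Other approaches impose conditions on a convex set of states [1, 4], or start from a category with direct sums [18]. Our axioms for reflections are essentially those of Mayet's orthosymmetric ortholattices [24]. Mayet also used automorphisms to single out the complex field among Hilbert lattices [25].

The role of stability resembles that of the third dimension in Desargues' theorem. A projective plane need not have coordinates, but a plane lying in a larger space does. Likewise, a logic with reflections need not come from an algebra, but every corner with enough room around it does.

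## 3 Symmetric diagrams

In this section $L$ is a complete orthomodular lattice.

### 3.1 Reflections

**Definition 3.1.** A *system of reflections* on $L$ is a family of automorphisms $\sigma_p$, for $p\in L$, such that:

- (R1) $\sigma_pq=q$ if and only if $p$ and $q$ are compatible;
- (R2) $\sigma_p^2=1$, and $\sigma_p\sigma_q=\sigma_{p+q}$ whenever $p\perp q$;
- (R3) $\sigma_p\sigma_q\sigma_p=\sigma_{\sigma_pq}$.

We call $p$ the *mirror* of $\sigma_p$. By (R2), compatible $p,q$ satisfy $\sigma_p\sigma_q=\sigma_{p\triangle q}$, where $\triangle$ is symmetric difference. By (R3), $g\sigma_qg^{-1}=\sigma_{gq}$ for every product $g$ of reflections. Each interval $[0,e]$ inherits a system of reflections.

The *standard* system on the projections of an AW\*-algebra is $\sigma_pq=(1-2p)q(1-2p)$.

**Definition 3.2.** Two propositions are *mirror images* if some reflection exchanges them. A *frame* is an infinite sequence $e_0,e_1,\dots$ of pairwise orthogonal propositions, any two of which are mirror images.

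- The system is *stable* if there is a frame with join $1$ and an isomorphism $L\cong[0,e_0]$ preserving reflections.
- It has *quarter-turns* if each $\sigma_p$ is the square of an automorphism fixing every proposition compatible with $p$.
- A *distribution* is a function $\mu\colon L\to[0,1]$ with $\mu(1)=1$ which is additive on arbitrary orthogonal families. There are *enough distributions* if every $p\ne0$ has $\mu(p)>0$ for some $\mu$.

Geometrically, a distribution is a consistent choice of normal probability measures on the spaces of the diagram.

**Lemma 3.3.**

1. *Orthogonal mirror images $p,q$ are exchanged by some $\sigma_t$ with $t\le p+q$.*
2. *Suppose that the propositions $p_n,q_n$ are all mutually orthogonal, and that $p_n$ and $q_n$ are mirror images for each $n$. Then so are $\bigvee p_n$ and $\bigvee q_n$.*

*Proof.* (1) If $\sigma_s$ exchanges $p$ and $q$, it fixes $p+q$. So $s=t+t'$ with $t\le p+q$ and $t'\perp p+q$. Now $\sigma_s=\sigma_t\sigma_{t'}$, and $\sigma_{t'}$ fixes $p$ and $q$.

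(2) Choose $t_n\le p_n+q_n$ as in (1) and put $t=\bigvee t_n$. Since $t-t_n\perp p_n$, we have $\sigma_tp_n=\sigma_{t_n}\sigma_{t-t_n}p_n=q_n$. ∎

**Remark 3.4.** For the complex algebras we characterise, the reflections are determined by the diagram. Let $A$ be a complex AW\*-algebra without type $\mathrm I_2$ summand. An involutive automorphism of $\mathcal P(A)$ satisfying (R1) for $p$ extends to a Jordan \*-automorphism $\Phi$ [14, Theorem 4.3], which fixes the commutant of $p$.

If $x=x^*$ and $px+xp=x$, then $y=x+\Phi(x)$ satisfies the same equations. It is fixed by $\Phi$, hence so are its spectral projections, and so it commutes with $p$. This forces $y=0$. Thus $\Phi$ is conjugation by $1-2p$.

### 3.2 Examples

Both parts of the stability condition are needed.

**Example 3.5.** Let $F\subset\mathbb C$ be the field of algebraic numbers. The lattice of subspaces of $F^3$ has reflections, quarter-turns and enough distributions. It is countable and not Boolean, so it comes from no von Neumann algebra.

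**Example 3.6.** Let $\Gamma_0$ be the projective unitary group of $\ell^2$, and let $\Gamma=\Gamma_0*\mathbb Z$. Take one copy of $\mathcal P(B(\ell^2))$ for each coset in $\Gamma/\Gamma_0$, with the induced action of $\Gamma$, and glue the copies at $0$ and $1$.

A nontrivial element of $\Gamma_0$ fixes only one coset. Hence the conjugates of the standard reflections form a system of reflections on this lattice. It has quarter-turns, enough distributions, and a frame with join $1$. But two atoms from different copies have join $1$, which is impossible in an infinite-dimensional von Neumann algebra.

## 4 Reconstructing the ring

Fix a complete orthomodular lattice with a system of reflections and a frame $(e_i)_{i\ge0}$. In an operator algebra, contractions can be realised as corners of unitary matrices. We imitate this by taking double cosets in a group generated by reflections.

### 4.1 Technical preliminaries

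#### 4.1.1 Little lemmata

For finite $I\subset\mathbb N$, put $e_I=\bigvee_{i\in I}e_i$, and let $G_I$ be the group generated by the $\sigma_p$ with $p\le e_I$. We abbreviate $G_{\{0,2\}}$ to $G_{02}$, and so on. Let $G=\bigcup_IG_I$, and call $p$ *small* if $p\le e_I$ for some finite $I$.

The group $G_I$ fixes $e_I$ and everything orthogonal to $e_I$. It commutes with $G_J$ when $I\cap J=\emptyset$. If $g\in G$ and $ge_I=e_J$, then $gG_Ig^{-1}=G_J$.

**Lemma 4.1.** *Let $p,q$ be small. If $\sigma_p=\sigma_q$, then $p=q$. Consequently, $g\in G$ commutes with $\sigma_q$ if and only if $gq=q$, and $\sigma_p$ commutes with $\sigma_q$ if and only if $p$ and $q$ are compatible.*

*Proof.* If $\sigma_p=\sigma_q$, then $\sigma_p$ fixes $q$, so $p$ and $q$ are compatible. The element $z=p\triangle q$ has $\sigma_z=1$. It is therefore compatible with everything, and so fixed by every reflection. But $z$ is small, so by Lemma 3.3(2) some reflection takes it to an orthogonal proposition. Hence $z=0$. The rest follows from (R3) and (R1). ∎

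All permutations of $\mathbb N$ below have finite support.

**Lemma 4.2.** *There is a homomorphism from the group of permutations to $G$, which we suppress from the notation, such that $\pi e_i=e_{\pi i}$ and each transposition $(i\,j)$ is a reflection with mirror below $e_i+e_j$.*

*Proof.* By Lemma 3.3(1), choose a reflection $s_i$ exchanging $e_i$ and $e_{i+1}$, with mirror below $e_i+e_{i+1}$. The only Coxeter relation that needs proof is $(s_is_{i+1})^3=1$. We take $i=0$, the other cases being identical.

Put $w=(s_0s_1)^3=(s_0s_1s_0)(s_1s_0s_1)$. The two factors are reflections $\sigma_p,\sigma_q$ with $p,q\le e_0+e_2$, so $w\in G_{02}$. Both $s_0$ and $s_1$ conjugate $w$ to $w^{-1}$, so also $w\in G_{12}$ and $w\in G_{01}$. Therefore $w$ commutes with $G_{13}$, $G_{03}$ and $G_{23}$.

Let $r\in G_{13}$ be a reflection exchanging $e_1$ and $e_3$. Then $rs_0r\in G_{03}$ and $rs_1r\in G_{23}$, so $w$ commutes with $s_0$ and $s_1$. In particular $\sigma_p$ commutes with $w=\sigma_p\sigma_q$, and hence with $\sigma_q$.

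By Lemma 4.1, $w=\sigma_z$ for $z=p\triangle q\le e_0+e_2$, and $z$ is fixed by $s_0$ and $s_1$. Thus
$$z\le(e_0+e_2)\wedge(e_1+e_2)\wedge(e_0+e_1)=0,$$
and $w=1$. The last assertion holds because every transposition is conjugate to $s_0$. ∎

In particular, a permutation fixing $I$ pointwise lies in some $G_J$ with $J\cap I=\emptyset$. It therefore commutes with $G_I$ and fixes $[0,e_I]$ pointwise.

#### 4.1.2 Main lemma

We need an element of $G$ that acts like an orthogonal matrix with first column $\frac12(1,1,1,1)$. Put
$$a=(0\,2)(1\,3),\qquad b=(0\,1)(2\,3),\qquad u=\sigma_{e_2+e_3},\qquad v=\sigma_{e_1+e_3}.$$
These play the roles of the Pauli operators $X\otimes1$, $1\otimes X$, $Z\otimes1$ and $1\otimes Z$, which generate the Mermin–Peres square [26, 31].

For $W\in G_{0123}$ and distinct indices $i_0,\dots,i_3$, write $W(i_0,\dots,i_3)=\pi W\pi^{-1}$, where $\pi$ is any permutation with $\pi k=i_k$ for $0\le k\le3$. This does not depend on the choice of $\pi$.

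**Lemma 4.3.** *There is $W\in G_{0123}$ with the following properties, where $d=We_0$.*

1. *The element $a$ fixes $[0,d]$ pointwise, and $W^{-1}aW\in G_{123}$.*
2. *$ud\perp d$.*
3. *Let $I$ be finite, and let $\pi_0,\dots,\pi_3$ be permutations for which the sets $\pi_kI$ are disjoint. Then*
$$\mathbf W=\prod_{i\in I}W(\pi_0i,\pi_1i,\pi_2i,\pi_3i)$$
*fixes $\sum_k\pi_kp$ for each $p\le e_I$, and commutes with $\prod_k\pi_kg\pi_k^{-1}$ for each $g\in G_I$.*

*Proof.* Put $E=e_0+e_1+e_2+e_3$. The reflection $\sigma_E$ is central in $G_{0123}$, and we write $-g$ for $\sigma_Eg$. For $s=\sigma_p$ with $p\le E$, put $F(s)=E-p$. This is well defined by Lemma 4.1. We have
$$\sigma_{F(s)}=-s,\qquad F(-s)=E-F(s),\qquad gF(s)=F(gsg^{-1})\quad(g\in G_{0123}).$$
For two commuting reflections $s,t$ of this form, put $F(s,t)=F(s)\wedge F(t)$. Their mirrors are compatible, so $F(s,t)+F(-s,t)=F(t)$, and hence
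$$\sigma_{F(-s,t)}\,\sigma_{F(s,t)}=-t .$$
If an involution $c\in G_{0123}$ anticommutes with $s$ and commutes with $t$, then $c\,\sigma_{F(s,t)}\,c=\sigma_{F(-s,t)}$. Therefore
$$\sigma_{F(s,t)}\,c\,\sigma_{F(s,t)}=-ct. \tag{1}$$

Each of $a,b,u,v$ is a reflection with mirror below $E$. The pairs $a,u$ and $b,v$ anticommute, and the other four pairs commute. We have $e_0=F(u,v)$. Put $d=F(a,b)$. Four applications of (1) give
$$\sigma_de_0=F(-ub,-va),\qquad \sigma_{e_0}d=F(-av,-bu).$$
These are equal. So $W=\sigma_{e_0}\sigma_d$ satisfies $We_0=d$.

The mirror of $a$ is orthogonal to $d$, so that of $W^{-1}aW$ is orthogonal to $e_0$. This proves part 1. Part 2 follows from $ud=F(-a,b)$.

For part 3, let $a_i,b_i,d_i$ be the translates of $a,b,d$ to the indices $\pi_0i,\dots,\pi_3i$. Put $\mathbf a=\prod a_i$, $\mathbf b=\prod b_i$ and $\mathbf d=\sum d_i$, so that $\mathbf W=\sigma_{e_{\pi_0I}}\sigma_{\mathbf d}$. By (R2), $\mathbf a$ and $\mathbf b$ are reflections, and $\mathbf d$ is the complement in $\sum_ke_{\pi_kI}$ of the join of their mirrors.

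Permutations that agree on $I$ agree on $p$. So $\mathbf a$ and $\mathbf b$ permute the four summands of $\mathbf p=\sum_k\pi_kp$, and $\mathbf p$ is compatible with both mirrors. It is also compatible with each $e_{\pi_kI}$, and hence with $\mathbf d$. Thus $\mathbf W$ fixes $\mathbf p$ and commutes with $\sigma_{\mathbf p}=\prod_k\pi_k\sigma_p\pi_k^{-1}$. Finally, $g\mapsto\prod_k\pi_kg\pi_k^{-1}$ is a homomorphism on $G_I$, and the $\sigma_p$ generate $G_I$. ∎

### 4.2 Double cosets

Let $K$ be the union of the groups $G_I$ with $0\notin I$. Put $S=K\backslash G/K$, and write $[g]=KgK$. We multiply double cosets by the method of Olshanski and Neretin [28, 27], in the following form.

A *copy of $x\in S$ at $i$* is an element $\pi g\pi^{-1}$, where $[g]=x$, $g\in G_I$, $0\in I$ and $\pi0=i$. Its *workspace* is $\pi I\setminus\{i\}$.

Given a finite set $N\ni0$, an *expression* is a word whose letters are elements of $G_N$ and symbols $x^{(i)}$, with $x\in S$ and $i\in N$. To evaluate it, replace each symbol $x^{(i)}$ by a copy of $x$ at $i$, with workspaces disjoint from $N$ and from one another. Then take the double coset of the product. We denote the value by square brackets.

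**Lemma 4.4.** *The value of an expression does not depend on the chosen copies.*

*Proof.* Any two choices can be joined by changing one copy at a time, passing through a third choice with unused workspaces. So suppose that one copy $g$ of $x$ at $i$ is replaced by $g'$. Both workspaces avoid the union $N'$ of $N$ and the other workspaces.

Permutations fixing $0$ belong to $K$. Hence $g'=kgk'$ with $k,k'\in G_J$ and $i\notin J$. Conjugating this equation by a permutation that fixes $i$ and both workspaces pointwise changes neither $g$ nor $g'$. In this way we can arrange that $J\cap N'=\emptyset$. Then $k$ and $k'$ lie in $K$ and commute with all the other factors, so they can be moved to the ends and discarded. ∎

The following rules are now immediate on choosing copies.

- Letters involving disjoint sets of indices commute, and $\pi x^{(i)}=x^{(\pi i)}\pi$ for permutations $\pi$ of $N$.
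- A letter not involving the index $0$ may be deleted from either end.
- If $y$ is the value of an expression, then $y^{(i)}$ may be replaced by that expression, with $0$ renamed as $i$ and its other indices renamed as unused ones.

Define
$$xy=[x^{(0)}y^{(0)}],\qquad [g]^*=[g^{-1}],\qquad 1=[1],\qquad 0=[(0\,1)].$$
By the third rule, $S$ is a monoid with involution. The map $g\mapsto[g]$ is a homomorphism on $G_0$. Since $K$ fixes $[0,e_0]$ pointwise, we may also define the *range*
$$\rho([g])=\phi_{e_0}(ge_0).$$

**Lemma 4.5.** *For $x,y\in S$, we have $x^*y=0$ if and only if $\rho(x)\perp\rho(y)$. In particular, $0$ is absorbing, and $y=0$ if and only if $\rho(y)=0$.*

*Proof.* We first show that $[g]=0$ if and only if $ge_0\perp e_0$. Necessity is clear. For sufficiency, let $g\in G_I$ with $0\in I$, and put $s=(0\,j)$ for some $j\notin I$. The mirror of $k=gsg^{-1}$ lies below $ge_0+e_j$, which is orthogonal to $e_0$. So $k\in K$. Also $sgs\in K$. As $g=ks(sgs)$, we get $[g]=[s]=0$.

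Now write $x=[g]$ and $y=[h]$, with $g\in G_I$, $h\in G_J$ and $I\cap J=\{0\}$. Then $x^*y=[g^{-1}h]$ vanishes if and only if $ge_0\perp he_0$. Apply Lemma 2.1 with $f=e_0$. The last assertions follow from $\rho(0)=0$ and $\rho(1)=e_0$. ∎

We next define averages by
$$M(x_0,x_1,x_2,x_3)=\big[W^{-1}x_0^{(0)}x_1^{(1)}x_2^{(2)}x_3^{(3)}W\big],\qquad m(x,y)=M(x,x,y,y).$$
For operators, this is the circuit for a linear combination of unitaries used in quantum computation [6].

**Lemma 4.6.** *For $x,y,z,w\in S$ and $q\le e_0$:*

1. *$m(1,1)=1$, $\ m(x,y)^*=m(x^*,y^*)$ and $m(x,y)=m(y,x)$;*
2. *$m(zx,zy)=z\,m(x,y)$ and $m(xz,yz)=m(x,y)\,z$;*
3. *$m(m(x,y),m(z,w))=m(m(x,z),m(y,w))$;*
4. *$\rho(m(1,[\sigma_q]))=e_0-q$;*
5. *$\rho(m(1,0))=e_0$.*

*Proof.* (1) The first two identities are clear. Exchanging $x$ and $y$ amounts to conjugating the four symbols by $a$. This conjugates the whole expression by $W^{-1}aW\in G_{123}$, and so preserves its value.

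(2) The value $m(zx,zy)$ is that of
$$W^{-1}z^{(0)}z^{(1)}z^{(2)}z^{(3)}\,x^{(0)}x^{(1)}y^{(2)}y^{(3)}W .$$
Choose the four copies of $z$ to be conjugates $\pi_kg\pi_k^{-1}$ of a single representative, and let $\mathbf g$ be their product. In Lemma 4.3(3) we have $\mathbf W=Wh$, where $h\in K$ involves only these four workspaces. Thus $W^{-1}\mathbf g=h\,\mathbf g\,h^{-1}W^{-1}$.

The factor $h^{-1}$ commutes with everything to its right, so both $h$ and $h^{-1}$ may be discarded. The symbols $z^{(1)},z^{(2)},z^{(3)}$ can then be deleted from the left, leaving $z\,m(x,y)$. The other identity follows by taking adjoints.

(3) Label sixteen indices by pairs $(i,j)$ with $0\le i,j\le3$, giving the index $0$ the label $(0,0)$. Let $U$ be the product of the translates of $W$ to the four rows, and $V$ the corresponding product over the columns. By Lemma 4.3(3), $UV=VU$. For any array $(x_{ij})$ in $S$, the rules give
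$$M\big(M(x_{0\bullet}),\dots,M(x_{3\bullet})\big)=\Big[(UV)^{-1}\prod_{i,j}x_{ij}^{(i,j)}\;UV\Big],$$
because the three factors of $V$ not involving $(0,0)$ may be deleted.

The permutation $(i,j)\mapsto(j,i)$ lies in $K$ and exchanges $U$ and $V$ by conjugation. It therefore commutes with $UV$, and the value is unchanged on transposing the array. Apply this to the array with two rows $(x,x,y,y)$ followed by two rows $(z,z,w,w)$.

(4) Put $p=e_0-q$, and let $p_k,q_k\le e_k$ be the translates of $p,q$. Then $m(1,[\sigma_q])=[g]$ for $g=W^{-1}\sigma_{q_2+q_3}W$. By Lemma 4.3(3), $Wp\le\sum p_k$ and $Wq\le\sum q_k$.

So $\sigma_{q_2+q_3}$ fixes $Wp$. It acts on $Wq$ as $u=\sigma_{q_2+q_3}\sigma_{p_2+p_3}$ does, and $uWq\le ud\perp d$. Hence $gp=p$ and $gq\perp e_0$, which gives $\phi_{e_0}(ge_0)=p$.

(5) We have $m(1,0)=[W^{-1}\theta W]$ with $\theta=(2\,4)(3\,5)$. Suppose that $r\le e_0$ is orthogonal to its range, so that $Wr\perp\theta d$. Lemma 2.1 with $f=e_0+e_1$ gives
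$$\phi_f(Wr)\perp\phi_f(\theta d)=\phi_f(d)\ge\phi_f(Wr).$$
Hence $Wr\perp f$. Applying $a$, which fixes $Wr$, gives $Wr\perp e_2+e_3$. So $Wr=0$. ∎

### 4.3 Main theorem

**Theorem 4.7.** *There is a Baer \*-ring $R$ and an isomorphism $p\mapsto\bar p$ from $[0,e_0]$ onto $\mathcal P(R)$, under which $\sigma_p$ becomes conjugation by $1-2\bar p$.*

*Proof.* Put $\eta=m(1,0)$. It is self-adjoint, and $\eta x=m(x,0)=x\eta$. Let $R$ be the monoid of fractions $\eta^{-n}x$, where $\eta^{-n}x=\eta^{-k}y$ if $\eta^{k+l}x=\eta^{n+l}y$ in $S$ for some $l$. Define
$$\eta^{-n}x+\eta^{-n}y=\eta^{-n-1}m(x,y).$$
By Lemma 4.6(1) and (2), this operation is well defined, commutative, distributive and compatible with the involution. Its neutral element is $0$. It is associative because, for $x,y,z\in S$,
$$(x+y)+z=\eta^{-2}m(m(x,y),m(0,z))=\eta^{-2}m(m(x,0),m(y,z))=x+(y+z).$$
Lemma 4.6(4) gives $1+[\sigma_{e_0}]=0$. So $R$ is a \*-ring, in which $\eta=\frac12$ and $[\sigma_{e_0}]=-1$.

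By Lemmata 4.5 and 4.6(5), $\eta x=0$ implies $x=0$ in $S$. So an element of $S$ vanishes in $R$ only if it vanishes in $S$. Thus, for $x,y\in S$,
$$x^*y=0\text{ in }R\iff\rho(x)\perp\rho(y). \tag{2}$$

For $p\le e_0$, put $\bar p=m(1,[\sigma_{e_0-p}])$. Then $\rho(\bar p)=p$, and in $R$ we have $\bar p=\frac12(1-[\sigma_p])$. This is a projection, and $\overline{e_0-p}=1-\bar p$. By (2), $\bar p(1-\bar q)=0$ if and only if $p\le q$. So $p\mapsto\bar p$ is an order embedding. The assertion about reflections follows from (R3).

Every subset of $R$ has the same right annihilator as a set $\{x_i^*\}$ with $x_i\in S$. Put $p=\bigvee_i\rho(x_i)$. By (2), an element $y\in S$ is annihilated by every $x_i^*$ if and only if $\bar py=0$. The annihilator is therefore $(1-\bar p)R$, and $R$ is a Baer \*-ring.

Finally, if $P$ is any projection of $R$, its annihilator $(1-P)R$ equals $(1-\bar p)R$ for some $p$. Hence $P=\bar p$. ∎

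## 5 Reconstructing the continuum

Let $R$ be a properly infinite Baer \*-ring. Write $1=\bigvee_nf_n$ with the $f_n$ orthogonal and equivalent, and put $f_I=\bigvee_{n\in I}f_n$.

We shall show that geometric series can be summed in $R$. For type I factors the conclusion amounts to Solèr's theorem [33, 20], whose proof also constructs vectors with geometrically decreasing coordinates.

### 5.1 Technical preliminaries

#### 5.1.1 Little lemmata

The next two lemmata use standard arguments [22, 2, 16]. We include the proofs to show that no further axioms are involved.

**Lemma 5.1.**

1. *If $I$ and its complement are infinite, then $f_I\sim1$. In particular, there are isometries $\alpha,\beta\in R$ with $\alpha\alpha^*+\beta\beta^*=1$.*
2. *Let $(v_n)$ and $(w_n)$ be sequences of partial isometries with $v_n^*v_n=w_n^*w_n$, and with $v_n^*v_k=0=w_n^*w_k$ for $n\ne k$. Let $P,Q$ be the range projections of the two sequences. There is $T=QTP$ with $T^*T=P$, $TT^*=Q$ and $Tv_n=w_n$ for all $n$.*

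*Proof.* First we prove (2) when $PQ=0$. Let $F$ be the range projection of $\{v_n+w_n\}$. Since $(v_n-w_n)^*(v_k+w_k)=0$ for all $n,k$, we have $F(v_n-w_n)=0$. So $2Fv_n=2Fw_n=v_n+w_n$. Then $T=2QFP$ satisfies $Tv_n=w_n$ and $T^*w_n=v_n$, whence $T^*T=P$ and $TT^*=Q$.

It follows that $f_I\sim f_J$ for disjoint infinite sets $I,J$. For (1), let $J$ be the complement of $I$, and split $I$ into infinite sets $I_1,I_2$. Then $f_J\sim f_{I_1}$ and $f_I\sim f_J\sim f_{I_2}$. Adding, we obtain $1\sim f_I$.

For (2) in general, apply the first case to $(\alpha v_n)$ and $(\beta w_n)$ to ob$\vphantom{T}$tain $T'$, and take $T=\beta^*T'\alpha$. ∎

Fix $\alpha,\beta$ as above. They identify $R$ with $M_2(R)$. Let $R_+=\{y^*y:y\in R\}$, and write $x\le y$ for $y-x\in R_+$. Put
$$\|x\|=\inf\{\sqrt\lambda:\lambda\in\mathbb Q_{>0},\ x^*x\le\lambda\},\qquad B=\{x\in R:\|x\|<\infty\}.$$
Part 2 of the next lemma justifies the use of rational numbers.

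**Lemma 5.2.**

1. *$R_+$ is closed under addition.*
2. *For each $y$, the graph $(\alpha+\beta y)R$ is generated by a projection, and $1+y^*y$ is invertible. Hence $R$ is a $\mathbb Q$-algebra, and $R_+$ is closed under positive rational multiples.*
3. *$B$ is a \*-subalgebra containing all projections. On it, $\|\cdot\|$ is a submultiplicative seminorm with $\|x^*\|=\|x\|$ and $\|x\|^2\le\|x^*x+y^*y\|$.*

*Proof.* (1) We have $x^*x+y^*y=(\alpha x+\beta y)^*(\alpha x+\beta y)$.

(2) Put $\gamma=\alpha+\beta y$. Then $\gamma R$ is the right annihilator of $y\alpha^*-\beta^*$, so it is generated by a projection $P=\gamma z$. Thus $\gamma=P^*\gamma=z^*\gamma^*\gamma$, and $1=\alpha^*\gamma=\alpha^*z^*\gamma^*\gamma$. The self-adjoint element $\gamma^*\gamma=1+y^*y$ has a left inverse, and so is invertible. By (1), positive integers are of this form. Lastly, $\frac kn\,y^*y=kn\,(y/n)^*(y/n)$.

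(3) Projections are bounded, and submultiplicativity is clear. The remaining claims follow from these relations, valid for positive rational $\lambda$ and self-adjoint $h$:
$$(x+y)^*(x+y)\le(1+\lambda)x^*x+(1+\lambda^{-1})y^*y,$$
$$\lambda(\lambda-xx^*)=(\lambda-xx^*)^2+x(\lambda-x^*x)x^*,$$
$$2\lambda(\lambda-h)=(\lambda-h)^2+(\lambda^2-h^2).$$
The first gives the triangle inequality, and the second gives $\|x^*\|=\|x\|$. The third shows that $h\le\lambda$ whenever $\lambda>\|h\|$. Apply this to $h=x^*x+y^*y$. ∎

#### 5.1.2 Main lemma

Call a sequence $\mathbf x=(x_0,x_1,\dots)$ in $R$ *contractive* if $x_n^*x_n\le1$ for all $n$. Write $\mathbf x'=(x_1,x_2,\dots)$.

**Lemma 5.3.** *There is a map $\Sigma$ from contractive sequences to $B$ such that*
$$\|\Sigma(\mathbf x)\|\le\tfrac43,\qquad \Sigma(\mathbf x)=x_0+\tfrac14\Sigma(\mathbf x'),$$
*and $\Sigma(4\mathbf x)=4\Sigma(\mathbf x)$ whenever $4\mathbf x$ is also contractive.*

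*Proof.* The element $t=1-\frac12\beta$ satisfies
$$t^*t=\tfrac14+\tfrac12(1-\beta)^*(1-\beta),\qquad tt^*=\tfrac14+\tfrac14\alpha\alpha^*+\tfrac12(1-\beta)(1-\beta)^* .$$
Both are invertible by Lemma 5.2, so $t$ is invertible. Put $\xi=t^{-1}\alpha$. Then $\xi=\alpha+\frac12\beta\xi$. Hence $\xi^*\xi=1+\frac14\xi^*\xi$, that is, $\xi^*\xi=\frac43$.

The isometries $v_n=\beta^n\alpha$ have orthogonal ranges. Let $P$ be their range projection. Given $\mathbf x$, write $1-x_n^*x_n=y_n^*y_n$. The elements
$$w_n=\alpha v_nx_n+\beta v_ny_n$$
are also isometries with orthogonal ranges. Take $T$ from Lemma 5.1(2) and put $D(\mathbf x)=\alpha^*T$. Then $\|D(\mathbf x)\|\le1$, and
$$D(\mathbf x)v_n=v_nx_n\quad(n\ge0),\qquad D(\mathbf x)(1-P)=0 .$$
These equations determine $D(\mathbf x)$, so $D(4\mathbf x)=4D(\mathbf x)$ when both are defined.

Since $(1-P)\beta^*v_n=0$ for all $n$, we have $P\beta(1-P)=0$. Multiplying on the right by each $v_n$ and by $1-P$ now verifies that $D(\mathbf x)\beta=\beta D(\mathbf x')$. Also $D(\mathbf x)\alpha=\alpha x_0$.

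Define $\Sigma(\mathbf x)=\xi^*D(\mathbf x)\xi$. The norm bound and homogeneity are immediate, and
$$\Sigma(\mathbf x)=\big(\alpha+\tfrac12\beta\xi\big)^*\big(\alpha x_0+\tfrac12\beta D(\mathbf x')\xi\big)=x_0+\tfrac14\Sigma(\mathbf x').\qquad∎$$

### 5.2 Main theorem

**Theorem 5.4.** *$B$ is a real AW\*-algebra, and $\mathcal P(B)=\mathcal P(R)$.*

*Proof.* Suppose that $\|x\|=0$. The sequence $\mathbf x=(4^nx)$ is contractive, and $\mathbf x'=4\mathbf x$. Lemma 5.3 gives $\Sigma(\mathbf x)=x+\Sigma(\mathbf x)$, so $x=0$. Thus $\|\cdot\|$ is a norm.

For any contractive sequence, iterating the recursion gives
$$\Big\|\Sigma(\mathbf x)-\sum_{n<N}4^{-n}x_n\Big\|\le\tfrac43\,4^{-N}.$$
Every Cauchy sequence has a subsequence whose successive differences are $4^{-n}x_n$ with $\|x_n\|<1$. So $B$ is complete.

Multiplication by rationals now extends continuously to the reals, and Lemma 5.2(3) makes $B$ a real C\*-algebra. Since $B$ contains all projections of $R$, the right annihilator in $B$ of any subset has the form $PR\cap B=PB$. ∎

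The isometries $\alpha,\beta$ lie in $B$, as do all partial isometries. So $B\cong M_2(B)$, and Lemmata 5.1 and 5.2 apply to $B$ itself.

## 6 Duality

### 6.1 Complex scalars

**Lemma 6.1.** *Let $B$ be a properly infinite real AW\*-algebra whose standard reflections have quarter-turns. Then $B$ is the underlying real algebra of a complex AW\*-algebra.*

*Proof.* Identify $B$ with $M_2(B)$. Let $\tau$ be a quarter-turn for $p=\mathrm{diag}(1,0)$, and put
$$\gamma=\tfrac12\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$
Since $\tau$ commutes with $\sigma_p=\tau^2$ and $\sigma_p\gamma=1-\gamma$, we have $\sigma_p(\tau\gamma)=1-\tau\gamma$. Hence
$$\tau\gamma=\tfrac12\begin{pmatrix}1&z^*\\z&1\end{pmatrix}$$
for a unitary $z\in B$.

For every projection $q$, the matrix $\mathrm{diag}(q,q)$ is fixed by $\tau$ and commutes with $\gamma$. So it commutes with $\tau\gamma$, and $z$ commutes with $q$. This makes $z$ central. Indeed, viewed in $M_2(B)$, it has the form $\mathrm{diag}(z_1,z_2)$ and preserves the graph of every $y\in B$, so that $z_2y=yz_1$ for all $y$.

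Let $c$ be the central projection generating the annihilator of $z-1$, or that of $z+1$. Then $\tau$ fixes $\mathrm{diag}(c,c)$, and takes $c\gamma$ to $c\gamma$ or to $c(1-\gamma)$. In either case $\tau^2$ fixes $c\gamma$. But $\sigma_p(c\gamma)=c(1-\gamma)$, so $c=0$. Thus the central skew-adjoint element
$$k=z-z^*=z^*(z-1)(z+1)$$
has zero annihilator.

The range projections of $(|k|-\frac1n)_+$ are central and increase to $1$. Taking differences gives orthogonal central projections $c_n$ with join $1$, such that $|k|c_n$ is invertible in $Bc_n$. Put $J_n=k(|k|c_n)^{-1}$. Lemma 5.1(2) provides $J\in B$ with $Jc_n=J_n$.

Multiplying by each $c_n$ shows that $J$ is central, $J^*=-J$ and $J^2=-1$. Let $i$ act as $J$. The C\*-identity shows that the norm is homogeneous for complex scalars. ∎

### 6.2 Normal states

We use two published results.

- **Hamhalter** [14, Proposition 3.3 and Corollary 3.9]. Let $B$ be a complex AW\*-algebra without type $\mathrm I_2$ summand. Every bounded, finitely additive function on $\mathcal P(B)$ extends to a function on $B$ that is bounded on the unit ball, linear on each commutative AW\*-subalgebra, and linear on the AW\*-subalgebra generated by $1$ and any two projections.
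- **Pedersen** [30]. A complex AW\*-algebra with a separating family of states that are completely additive on projections is \*-isomorphic to a von Neumann algebra.

The following lemma uses the dilation argument of Christensen [7].

**Lemma 6.2.** *Let $B$ be a complex AW\*-algebra with $1=\bigvee_{n\ge0}f_n$, where the $f_n$ are orthogonal and equivalent. Put $e=f_0$. Every finitely additive $\mu\colon\mathcal P(B)\to[0,1]$ agrees on $\mathcal P(eBe)$ with a positive linear functional.*

*Proof.* Extend $\mu$ by Hamhalter's theorem. By spectral approximation, the extension is nonnegative on positive elements. It suffices to prove that $\mu(x_1+x_2)=\mu(x_1)+\mu(x_2)$ whenever $x_1,x_2,x_3\in eBe$ are positive with sum $e$.

Let $0<\varepsilon<1$. Choose three of the $f_n$ with $n>0$, say $q_1,q_2,q_3$, whose sum $q$ has $\mu(q)<\varepsilon$. Choose $v_k$ with $v_k^*v_k=e$ and $v_kv_k^*=q_k$. Put
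$$v=\sum_kv_kx_k^{1/2},\qquad s=v+v^*+1-e-vv^* .$$
Then $s$ is a self-adjoint unitary commuting with $e+q$. The projections $r_k=sq_ks\le e+q$ are orthogonal, and $er_ke=x_k$.

For any projection $r\le e+q$, the element $y=e^\perp re^\perp$ commutes with $q$ and satisfies $0\le y\le q$. So $\mu(y)<\varepsilon$. The Cauchy–Schwarz inequality on the algebra generated by $1,e,r$ gives
$$|\mu(r)-\mu(ere)|\le\mu(y)+2\mu(y)^{1/2}\le3\sqrt\varepsilon .$$
Apply this to $r_1$, $r_2$ and $r_1+r_2$, and let $\varepsilon\to0$. ∎

### 6.3 Main theorem

We first prove a local statement, which does not require stability.

**Theorem 6.3.** *Let $L$ be a complete orthomodular lattice with a system of reflections, and let $(e_n)$ be a frame. Then $[0,e_0]$, with its reflections, is isomorphic to the projection lattice of a real AW\*-algebra $A$ with the standard reflections. If there are quarter-turns, $A$ is complex. If there are also enough distributions, $A$ is a von Neumann algebra.*

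*Proof.* Partition $\mathbb N$ into infinite sets $N_0,N_1,\dots$, with $0\in N_0$. By Lemma 3.3(2), the propositions $E_i=\bigvee_{n\in N_i}e_n$ form a frame. Theorem 4.7 identifies $[0,E_0]$ with the projections of a Baer \*-ring.

The $e_n$ with $n\in N_0$ are mirror images within $[0,E_0]$, by Lemma 3.3(1). They therefore become equivalent projections with join $1$. By Theorem 5.4, $[0,E_0]=\mathcal P(B)$ for a properly infinite real AW\*-algebra $B$. Take $A=e_0Be_0$.

A quarter-turn for $p\le E_0$ fixes $E_0$, and so restricts to $\mathcal P(B)$. Lemma 6.1 then makes $B$, and hence $A$, complex.

In that case, Lemma 6.2 shows that each distribution restricts to a completely additive positive functional on $A$. Every nonzero positive element of $A$ dominates a positive multiple of a nonzero projection. So if there are enough distributions, these functionals are separating, and Pedersen's theorem applies. ∎

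**Theorem 6.4.** *A complete diagram is the spectral presheaf of*

1. *a properly infinite real AW\*-algebra if and only if it admits a stable system of reflections;*
2. *a properly infinite complex AW\*-algebra if and only if it admits a stable system of reflections with quarter-turns;*
3. *a properly infinite von Neumann algebra if and only if it satisfies the condition in (2) and has enough distributions.*

*Proof.* Let $A$ be a properly infinite AW\*-algebra, with the standard reflections. By Lemma 5.1(1), $1$ is the join of orthogonal projections $e_n\sim1$. If $v^*v=e_n$ and $vv^*=e_k$ with $n\ne k$, then the reflection in $\frac12(e_n+e_k-v-v^*)$ exchanges $e_n$ and $e_k$. So $(e_n)$ is a frame. An isometry with range $e_0$ gives an isomorphism $A\cong e_0Ae_0$, so the system is stable.

If $A$ is complex, conjugation by $p^\perp+ip$ is a quarter-turn for $p$. If $A$ is a von Neumann algebra, its normal states provide enough distributions.

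Conversely, suppose that the logic $L$ has a stable system of reflections. Theorem 6.3 gives isomorphisms $L\cong[0,e_0]\cong\mathcal P(A)$ preserving reflections, with $A$ of the required kind. They take a frame with join $1$ to a sequence of orthogonal, equivalent projections with join $1$. Hence $A$ is properly infinite. ∎

**Corollary 6.5.** *Let $\mathsf Q$ be the category of complete diagrams satisfying the conditions in Theorem 6.4(3), with all maps of complete diagrams as morphisms.*

1. *The spectral presheaf is a dual equivalence between $\mathsf Q$ and the category of properly infinite von Neumann algebras with normal unital Jordan \*-homomorphisms.*
2. *A diagram is the spectral presheaf of a von Neumann algebra if and only if it is a corner of an object of $\mathsf Q$.*

*Proof.* (1) Essential surjectivity is Theorem 6.4. A normal unital Jordan \*-homomorphism restricts to a normal \*-homomorphism on each context. It thus gives a map of diagrams, by which it is determined.

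Conversely, a map of diagrams gives a unital map $\mathcal P(A)\to\mathcal P(B)$ preserving orthogonality and orthogonal joins. Bunce and Wright [5] prove that such a map extends to a Jordan \*-homomorphism when $A$ has no type $\mathrm I_2$ summand. The extension is normal because its composite with each normal state is completely additive.

(2) Corners of von Neumann algebras are von Neumann algebras, and every $A$ is a corner of $A\mathbin{\bar\otimes}B(\ell^2)$. ∎

The spatial diagram $G_{\mathsf W}(A)$ of [8] has further arrows, given by inner automorphisms. Every unitary in a properly infinite von Neumann algebra is a product of four symmetries [11]. These arrows are therefore exactly the restrictions of products of reflections, and Theorem 6.4 characterises those spatial diagrams too.

## 7 Conclusions

For properly infinite von Neumann algebras, the spaces proposed in [15, 8] now have an intrinsic description. Completeness and the existence of enough distributions are the conditions already present in the commutative case. The noncommutative conditions are reflections, quarter-turns and stability. Addition of incompatible observables and the real numbers themselves follow from reflections and stability alone.

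There are three limitations.

1. The duality concerns Jordan homomorphisms. This is unavoidable, since an algebra and its opposite have the same diagram.
2. Finite algebras are characterised only as corners. Example 3.5 shows that an intrinsic description of them needs some replacement for stability.
3. General C\*-algebras are not covered. The ring of Section 4 can be built from finite configurations, but its Baer property and the summation argument of Section 5 use completeness of the lattice. It would be interesting to find weaker gluing conditions that characterise the diagrams of multiplier algebras of stable C\*-algebras.
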